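# Polynomially fat shellable spheres and the maximum fatness of 3-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hinman constructed shellable, dual shellable, strongly regular CW 3-spheres with $\Theta(n)$ vertices and facets and $\Theta(n\alpha(n))$ edges, where $\alpha$ is the inverse Ackermann function. We construct such spheres with $\Theta(n^{4/3})$ edges. Without the shellability requirements we obtain $\Theta(n^{3/2})$ edges, which is optimal. The previous record for that problem, due to Eppstein, Kuperberg and Ziegler, was $\Theta(n^{13/12})$.

## 1. Introduction

A regular CW complex is *strongly regular* if the intersection of any two closed cells is a closed cell or is empty. In this paper a *3-sphere* is a finite strongly regular CW complex homeomorphic to $S^3$. If it has $f_i$ cells of dimension $i$, its *fatness* is $(f_1+f_2-20)/(f_0+f_3-10)$.

The boundary of a convex 4-polytope is a 3-sphere that is both shellable and dual shellable. Whether 4-polytopes can be arbitrarily fat is a well-known open problem.

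### Previous results

To my knowledge, the best previous results are the following.

* Hinman [H] constructed shellable, dual shellable 3-spheres with $f$-vector $(\Theta(n),\Theta(n\alpha(n)),\Theta(n\alpha(n)),\Theta(n))$. Their fatness is $\Theta(\alpha(n))$.
* Eppstein, Kuperberg and Ziegler [EKZ] constructed 3-spheres with $n$ vertices and fatness $\Omega(n^{1/12})$. These are not known to be shellable.
* Ziegler [Z] constructed 4-polytopes of fatness $9-\varepsilon$. A theorem of Edelsbrunner and Sharir [ES] implies that every 4-polytope satisfies
$$f_1+f_2=O\big((f_0+f_3)^{4/3}\big);\tag{1}$$
see also [Er].

### New results

**Theorem 1.** *For all large $n$ there is a shellable and dual shellable 3-sphere with $f$-vector*
$$\big(\Theta(n),\ \Theta(n^{4/3}),\ \Theta(n^{4/3}),\ \Theta(n)\big).$$

This raises the fatness in Hinman's theorem from $\alpha(n)$ to $n^{1/3}$, which also exceeds the previous record for arbitrary spheres. It shows that no improvement of (1) can hold for all shellable, dual shellable spheres.

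For arbitrary spheres we determine the exact order of growth.

**Theorem 2.**

*(a) For all large $n$ there is a 3-sphere with $f$-vector $\big(\Theta(n),\Theta(n^{3/2}),\Theta(n^{3/2}),\Theta(n)\big)$.*

*(b) Every 3-sphere satisfies $f_1+f_2\le(\sqrt{2f_0}+3)(f_0+f_3)$.*

*Hence the maximum fatness of a 3-sphere with at most $n$ vertices is $\Theta(\sqrt n)$.*

The new content of Theorem 2 is part (a). Part (b) is an elementary double count, in the spirit of the quadratic inequalities of Bayer [Ba] and Ling [L].

Brinkmann and Ziegler [BZ] found six $f$-vectors of 3-spheres that are not $f$-vectors of 4-polytopes, and asked for infinitely many. Comparing Theorem 2(a) with (1) answers this.

**Corollary 3.** *Infinitely many $f$-vectors of 3-spheres are not $f$-vectors of 4-polytopes.*

### Sources of the ideas

The proof of Theorem 1 uses Hinman's idea of placing the vertices on a convex polygon and stacking the facets above it. Its large facets are prisms arranged locally like a surface times a path, as in [EKZ]. Their positions imitate the grid example for the Szemerédi–Trotter theorem (see [El]).

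The proof of Theorem 2(a) combines a triangulated circle bundle with the classical use of quadratic functions modulo a prime to avoid 4-cycles. It then merges chains of tetrahedra into single cells. Related carving operations appear in [NSW].

## 2. Preliminaries

Cells are closed, and all gluings are piecewise linear (PL).

**Lemma 4.** *(a) Let $K$ be a regular CW complex whose maximal cells are combinatorially convex polytopes. Suppose that the set of common vertices of any two maximal cells is empty or is the vertex set of a cell contained in both. Then $K$ is strongly regular.*

*(b) Adding a cone with a new apex over a subcomplex preserves strong regularity.*

*Proof.* (a) Let $F,G$ be maximal cells whose common vertices span the common cell $C$. A cell in $F\cap G$ is a face of the polytope $F$ with all its vertices in $C$, so it is a face of $C$. Thus $F\cap G=C$. For faces $\sigma\subseteq F$ and $\tau\subseteq G$, the set $\sigma\cap\tau=(\sigma\cap C)\cap(\tau\cap C)$ is an intersection of two faces of $C$.

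(b) We have $(z*\sigma)\cap\tau=\sigma\cap\tau$ and $(z*\sigma)\cap(z*\tau)=z*(\sigma\cap\tau)$. ∎

Shellability and dual shellability are defined as in [H], following Björner and Wachs [BW]. We need only three standard facts, all from [H, §2.3].

* **(S1)** An ordering of the facets of a 3-sphere is a shelling if each facet other than the first and last meets the union of the earlier facets in a closed disc.
* **(S2)** Let $W$ be a strongly regular 2-sphere and let $W^-\subset W$ be a disc made of 2-cells. Then $W$ has a shelling $\tau_1,\dots,\tau_r$ that begins with the 2-cells of $W^-$. For $1<i<r$, the intersection $\tau_i\cap\bigcup_{j<i}\tau_j$ is a path with at least one edge.
* **(S3)** An ordering of the vertices of a 3-sphere $S$ is a dual shelling if the following holds for each vertex $v$ other than the first and last. The part of the vertex figure $S/v$ covered by the open stars of the earlier vertices is a union of open vertex stars of $S/v$, and is an open disc.

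We identify the vertices of $S/v$ with the neighbours of $v$. Two neighbours $u,u'$ are adjacent in $S/v$ when the edges $vu$ and $vu'$ lie in a common 2-cell.

**Lemma 5.** *A vertex ordering is a dual shelling if every vertex $v$ other than the first and last satisfies the following.*

* **(D1)** *Every cell containing $v$ and an earlier vertex contains an edge from $v$ to an earlier vertex.*
* **(D2)** *The earlier neighbours of $v$ induce a nonempty connected subgraph of $S/v$, and so do the later neighbours.*

*Proof.* By (D1), the set in (S3) is the union of the open stars in $S/v$ of the earlier neighbours. Its complement is the subcomplex induced by the later neighbours. By (D2), both sets are nonempty and connected. A nonempty connected open subset of $S^2$ with nonempty connected complement is an open disc. ∎

## 3. Proof of Theorem 1

Fix an even integer $q\ge4$. We construct a sphere with $f_0,f_3=\Theta(q^3)$ and $f_1,f_2=\Theta(q^4)$. Taking $q$ close to $n^{1/3}$ then proves the theorem.

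For $1\le x,a\le q$ put
$$g(x,a)=3\lfloor xa/2\rfloor .$$
Since $\lfloor xa/2\rfloor$ differs from $xa/2$ only when $x$ and $a$ are both odd,
$$g(x+1,a+1)-g(x+1,a)-g(x,a+1)+g(x,a)=\begin{cases}0&\text{if }x\equiv a\pmod 2,\\ 3&\text{otherwise.}\end{cases}\tag{2}$$

### 3.1 A sequence of dissections

For $1\le x\le q$, *column* $x$ consists of the symbols $(x,y)$ with $y=0,1,\dots,3q^2$. We also take symbols $j_1,\dots,j_q$. Let $\Pi$ be a strictly convex polygon whose vertices, in order, are
$$\text{column }1,\ j_1,\ \text{column }2,\ j_2,\ \dots,\ \text{column }q,\ j_q .$$
Odd columns are listed with $y$ increasing and even columns with $y$ decreasing. Column $q+1$ means column $1$. Thus $j_x$ lies between the high ends of columns $x$ and $x+1$ when $x$ is odd, and between their low ends when $x$ is even.

A *dissection* is a subdivision of $\Pi$ by noncrossing diagonals. Its polygons are called *tiles*.

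For $1\le a\le q$ and $0\le b\le q^2$ define:

* the vertex $v_x(a,b)=(x,\ g(x,a)+b)$;
* the $q$-gon $P(a,b)$ with vertices $v_1(a,b),\dots,v_q(a,b)$;
* its sides $e_x(a,b)=v_x(a,b)\,v_{x+1}(a,b)$, called *rungs*;
* for $b<q^2$, the quadrilateral $C_x(a,b)$ between $e_x(a,b)$ and $e_x(a,b+1)$.

Let $D(a,b)$ be the dissection with the following tiles:

1. the polygon $P(a,b)$;
2. the quadrilaterals $C_x(a,c)$, with $b\le c<q^2$ for odd $x$ and with $0\le c<b$ for even $x$;
3. for each $x$, the fan of triangles with apex $j_x$ that triangulates the remaining region at $j_x$. This region is cut off by $e_x(a,q^2)$ for odd $x$ and by $e_x(a,0)$ for even $x$.

Every edge of $D(a,b)$ is a rung, a *column edge* $(x,y)(x,y+1)$, or a *spoke*, meaning an edge at some $j_x$.

Two distinct dissections differ by a *flip with support $R$* if $R$ is a polygon that is a union of tiles in both, the dissections agree outside $R$, and no diagonal of $R$ belongs to both.

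The dissections $D(a,b)$ and $D(a,b+1)$ differ by a flip. It exchanges $P(a,b)$ and the $C_x(a,b)$ with $x$ odd for $P(a,b+1)$ and the $C_x(a,b)$ with $x$ even. These $q+2$ tiles are the 2-faces of a combinatorial prism, which we call $F(a,b)$.

Consider the sequence
$$\underbrace{D(1,q^2),\dots,D(1,0)}_{\text{round }1},\ \underbrace{D(2,0),\dots,D(2,q^2)}_{\text{round }2},\ \underbrace{D(3,q^2),\dots,D(3,0)}_{\text{round }3},\ \dots$$
of $q$ rounds with alternating directions. The directions are chosen so that the following holds.

**(∗)** If $x\equiv a\pmod 2$, then all rungs $e_x(a,\cdot)$ are present at the end of round $a$, and all rungs $e_x(a+1,\cdot)$ are present at the start of round $a+1$.

We interpolate between consecutive rounds. The diagonals common to the last dissection of round $a$ and the first dissection of round $a+1$ cut $\Pi$ into regions. In each region where these two dissections differ, we perform one flip, called a *transition flip*.

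This gives a sequence $D_0,D_1,\dots,D_m$ in which consecutive dissections differ by a prism flip or a transition flip.

### 3.2 The sphere

Let $B_0=z_0*D_0$ be the cone over the disc $D_0$ with a new apex $z_0$. Suppose we have built a ball $B_{t-1}$ with boundary $(z_0*\partial\Pi)\cup D_{t-1}$.

Let $R_t$ be the support of the $t$-th flip, and let $W_t^-$ be the part of $D_{t-1}$ in $R_t$. Take a new copy $W_t^+$ of the part of $D_t$ in $R_t$, and glue it to $W_t^-$ along $\partial R_t$. Fill the resulting 2-sphere $W_t$ as follows:

* for a prism flip, with a single 3-cell, the prism;
* for a transition flip, with the cone $o_t*W_t$, where $o_t$ is a new vertex.

This attaches a ball to $B_{t-1}$ along the disc $W_t^-$. The result $B_t$ is a ball with boundary $(z_0*\partial\Pi)\cup D_t$. Finally put
$$S=B_m\cup(z_1*\partial B_m),$$
where $z_1$ is a new vertex. This is a regular CW complex homeomorphic to $S^3$.

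### 3.3 Strong regularity

**Lemma 6.** *The common vertices of two distinct prisms, if there are any, form the vertex set of a face of each. If prisms from rounds $a<a'$ have common vertices in two different columns, then $a'=a+1$, and these columns are $x,x+1$ with $x<q$ and $x\equiv a\pmod 2$.*

*Proof.* Two prisms from the same round $a$ share exactly the vertices of a polygon $P(a,b)$, or none.

Now consider $F(a,b)$ and $F(a',b')$ with $a<a'$. Put
$$h(x)=g(x,a')+b'-g(x,a)-b\qquad(1\le x\le q).$$
The prisms share a vertex in column $x$ exactly when $|h(x)|\le1$. By (2), for $x<q$,
$$h(x+1)-h(x)=3\,\#\{c:\ a\le c<a',\ c\not\equiv x \pmod 2\}.$$
So $h$ is nondecreasing and constant modulo 3. An increment vanishes only if $a'=a+1$ and $x\equiv a\pmod 2$. In particular, two consecutive increments never both vanish.

Since $h$ is constant modulo 3, it takes at most one of the values $-1,0,1$. Hence the prisms meet in no column, in one column, or in two columns as described in the lemma.

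If they meet in one column, they share a vertex or a column edge. If they meet in two, they share a quadrilateral when $h(x)=0$, and a rung when $h(x)=\pm1$. ∎

**Lemma 7.** *(a) If an edge of some $D_t$ has both ends in a prism, then it is an edge of that prism.*

*(b) For each edge or tile, the indices $t$ for which it belongs to $D_t$ form an interval.*

*Proof.* (a) No prism contains a vertex $j_x$, so the edge is not a spoke. The claim is clear for column edges. A rung is an edge of some prism, so for rungs the claim follows from Lemma 6.

(b) The transition flips between two rounds keep all common edges, and remove or insert each other edge once. For edges it therefore suffices to consider the dissections $D(a,b)$.

Column edges are always present.

Consider the spoke from $j_x$ to $(x',y)$, where $x'\in\{x,x+1\}$. For odd $x$ it is present in round $a$ exactly when $y\ge g(x',a)+q^2$. For even $x$ it is present exactly when $y\le g(x',a)$. Since $g$ is nondecreasing in $a$, these rounds form an interval.

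Within round $a$, the rung $e_x(a,c)$ is present for $b\le c$ if $x$ is odd, and for $b\ge c$ if $x$ is even. Suppose a rung occurs in more than one round. By Lemma 6 it occurs in exactly two rounds $a$ and $a+1$, with $x\equiv a\pmod 2$. By (∗), its two intervals join up.

Finally, every tile is a triangle or a 2-face of a prism. By (a), no diagonal of a tile is ever an edge. So a tile belongs to $D_t$ exactly when all its sides do, and an intersection of intervals is an interval. ∎

An edge or tile common to $D_{t-1}$ and $D_t$ is not replaced by the $t$-th flip. By Lemma 7(b), each edge and each tile therefore corresponds to exactly one cell of $S$.

Let $K\subset S$ be the subcomplex formed by all tiles and prisms. Its maximal cells are prisms and fan triangles. We check the hypothesis of Lemma 4(a).

* For two prisms it is Lemma 6.
* For two triangles it is immediate.
* A fan triangle contains some $j_x$, so it shares at most two vertices with a prism. If it shares two, they span an edge of both cells by Lemma 7(a).

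Thus $K$ is strongly regular. The complex $S$ is obtained from $K$ by successively coning over subcomplexes, so $S$ is strongly regular by Lemma 4(b).

### 3.4 Shellability

We list the facets in the order of construction and check (S1).

*The first cone.* The dual graph of $D_0$ is a tree. So its tiles can be ordered with each one after the first meeting the union of the earlier ones in exactly one edge. The corresponding pyramids with apex $z_0$ are then attached along triangles.

*A prism flip.* The prism meets $B_{t-1}$ in the disc $W_t^-$.

*A transition flip.* By (S2), choose a shelling $\tau_1,\dots,\tau_r$ of $W_t$ that begins with $W_t^-$. Add the pyramids $o_t*\tau_i$ in this order, and put $\pi_i=\tau_i\cap\bigcup_{j<i}\tau_j$. Since $W_t\cap B_{t-1}=W_t^-$, the $i$-th pyramid meets the union of the earlier facets in

* $\tau_1$, if $i=1$;
* $\tau_i\cup(o_t*\pi_i)$, if $i>1$ and $\tau_i\subseteq W_t^-$;
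* $o_t*\pi_i$, if $\tau_i\subseteq W_t^+$.

In the second case this is two discs glued along a boundary path. In the third it is the cone over a path, or over a cycle when $i=r$. So it is always a disc.

*The last cone.* Add the pyramids with apex $z_1$ in the order of a shelling of $\partial B_m$. All but the last are attached along discs, as in the first two cases above.

Hence $S$ is shellable.

### 3.5 Dual shellability

Number the vertices of $\Pi$ as $1,\dots,\nu$ in their order along $\partial\Pi$. Order the vertices of $S$ as $z_0,1,\dots,\nu,z_1$, with each $o_t$ inserted between $\min R_t$ and $\min R_t+1$. Here $\min R_t$ is the smallest vertex of $R_t$, and ties among the $o_t$ are broken arbitrarily. We apply Lemma 5.

*Condition (D1).* The vertices of a tile, taken in increasing order, form a path of its edges. The same holds for a prism, using the boundary of the support of its flip. So (D1) holds for the cells of $K$. It passes to cones, because an apex is adjacent to every vertex of the base.

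*Condition (D2) at $o_t$.* The only earlier neighbour is $\min R_t$. The later neighbours are the other vertices of $R_t$, and they are connected along $\partial R_t$.

*Condition (D2) at a vertex $v$ of $\Pi$.* The vertex $z_0$ is an earlier neighbour and $z_1$ is a later one.

In each $D_t$, the neighbours of $v$ occur around $v$ as a subsequence of $v+1,\dots,\nu,1,\dots,v-1$. Consecutive ones are adjacent in $S/v$ through a tile. So every smaller neighbour is connected through smaller neighbours to $v-1$, which is adjacent to $z_0$ in $S/v$. Likewise every larger neighbour is connected through larger neighbours to $v+1$, which is adjacent to $z_1$.

The remaining neighbours are the $o_t$ with $v\in R_t$. If $v\neq\min R_t$, then $o_t$ is earlier than $v$, and it is adjacent in $S/v$ to the predecessor of $v$ in $R_t$. If $v=\min R_t$, then $o_t$ is later than $v$, and it is adjacent to the successor of $v$ in $R_t$.

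This proves (D2), so $S$ is dual shellable.

### 3.6 Counting faces

We compare the last dissection of round $a$ with the first of round $a+1$. Put $\delta_x=g(x,a+1)-g(x,a)$, so that $0\le\delta_x\le3q/2$. Both dissections have quadrilaterals $C_x$ only for $x\equiv a\pmod 2$. The tiles that lie in exactly one of the two dissections are counted as follows.

* There are two polygons $P$.
* For $x<q$ with $x\equiv a\pmod 2$, equation (2) gives $\delta_x=\delta_{x+1}$. Hence $C_x(a+1,c)=C_x(a,c+\delta_x)$ whenever both are defined. So at most $2\delta_x\le3q$ quadrilaterals differ for this $x$.
* For $x=q$, at most $2q^2$ quadrilaterals differ.
* The two fans at $j_x$ differ in at most $\delta_x+\delta_{x+1}+2\le3q+2$ triangles.

The total is at most $8q^2$. These tiles are exactly the bases of the pyramids added between the two rounds. So all transition flips together contribute at most $8q^3$ facets and at most $8q^3$ vertices.

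There are $q^3$ prisms, and $\nu=q(3q^2+2)$. The cones at $z_0$ and $z_1$ contribute at most $3\nu$ facets. Hence $f_0,f_3=\Theta(q^3)$.

Each round has $q(q^2+1)$ distinct rungs, and each rung occurs in at most two rounds. So $f_1\ge q^4/2$. Every facet has at most $3q$ edges, so $f_1=O(q^4)$. Euler's relation $f_2=f_1+f_3-f_0$ then gives $f_2=\Theta(q^4)$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2(b)

Let $F$ be a facet with $k_F$ vertices. Its boundary is a strongly regular 2-sphere, so $k_F\ge4$, and $F$ has at most $3k_F-6$ edges and at most $2k_F-4$ two-dimensional faces.

By strong regularity, an edge with both ends in $F$ is an edge of $F$. So the number of nonadjacent pairs of vertices in $F$ is at least
$$\binom{k_F}{2}-3k_F+6=\frac{(k_F-3)(k_F-4)}2\ \ge\ \frac{(k_F-4)^2}{2}.$$

Three distinct facets meet in a cell of dimension at most one, if they meet at all. Hence a nonadjacent pair lies in at most two facets, and $\sum_F(k_F-4)^2\le2f_0^2$.

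Each 2-cell lies in two facets, so the Cauchy–Schwarz inequality gives
$$f_2\le\sum_F(k_F-2)\le f_0\sqrt{2f_3}+2f_3 .$$
Using Euler's relation and $2\sqrt{f_0f_3}\le f_0+f_3$, we obtain
$$f_1+f_2=2f_2+f_0-f_3\le2f_0\sqrt{2f_3}+f_0+3f_3\le(\sqrt{2f_0}+3)(f_0+f_3).\qquad∎$$

## 5. Proof of Theorem 2(a)

Let $N$ be large, and choose a prime $p$ with $8N<p<16N$. We construct a sphere with $f_0,f_3=\Theta(N^2)$ and $f_1,f_2=\Theta(N^3)$. Taking $N$ close to $\sqrt n$ then proves the theorem.

We first build a triangulated 3-manifold $M$ with $\Theta(N^3)$ edges, whose tetrahedra fall into $\Theta(N^2)$ chains. We then turn $M$ into a simplicial sphere by changing only $O(N^2)$ tetrahedra. Finally we merge the chains into facets.

### 5.1 A surface and a shift function

Take $3N$ vertices $U_u,V_v,W_w$ with $0\le u,v,w\le N-1$. We call $U$, $V$ or $W$ the *letter* of a vertex. Put
$$d=d(u,v,w)=N-1-u-v-w .$$
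Let $T$ be the simplicial complex whose triangles are the $U_uV_vW_w$ with $d\in\{0,1\}$.

With $r=N-1-u$, the link of $U_u$ is the path $W_r,V_0,W_{r-1},V_1,\dots,W_0,V_r$. The other links are similar. So $T$ is a surface with every vertex on its boundary. It has $3N(N+1)/2$ edges, of which $3N$ are boundary edges.

Each interior edge lies in one triangle with $d=0$ and one with $d=1$. We can therefore orient $T$ by using the cyclic order $(U,V,W)$ when $d=0$ and $(U,W,V)$ when $d=1$.

The dual graph $G$ of $T$ is also the dual graph of the standard subdivision of a triangle into $N^2$ small triangles. There $u,v,w$ index the three rows that contain a small triangle. So $G$ is a connected piece of the plane honeycomb. Its bounded faces are $k=\binom{N-1}{2}$ *hexagons*, one for each nonnegative triple with $d(u,v,w)=2$. The nodes of this hexagon are
$$(u,v,w)+\epsilon,\qquad\epsilon\in\{0,1\}^3,\quad\epsilon_1+\epsilon_2+\epsilon_3\in\{1,2\}.\tag{3}$$

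Let $\varphi(d)=2d^2-d+1$, so that $\varphi(0)=1$ and $\varphi(1)=2$. For all triples in our range we have $-2N<d<N$. Moreover
$$\varphi(d)-\varphi(d')=(d-d')(2d+2d'-1).$$
The second factor is odd, and both factors are smaller than $p$ in absolute value. Hence **$\varphi$ is injective modulo $p$ on this range.**

Expand $\varphi(d(u,v,w))$ as a polynomial in $u,v,w$. Its only mixed terms are $4uv$, $4vw$ and $4wu$. By distributing its monomials, we can choose integer polynomials $s(U_u,V_v)$, $s(V_v,W_w)$ and $s(W_w,U_u)$, each in the two indicated variables, such that
$$s(U_u,V_v)+s(V_v,W_w)+s(W_w,U_u)=\varphi(d(u,v,w)).\tag{4}$$
Extend $s$ to all ordered pairs of vertices with different letters by requiring
$$s(X,Y)+s(Y,X)=1.\tag{5}$$
Since $\varphi(0)=1$ and $3-\varphi(1)=1$, every positively oriented triangle $(X,Y,Z)$ of $T$ satisfies
$$s(X,Y)+s(Y,Z)+s(Z,X)=1.\tag{6}$$

### 5.2 A circle bundle

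Let $M$ be the simplicial complex with vertices $(X,i)$, where $X$ is a vertex of $T$ and $i\in\mathbb Z_p$. Its tetrahedra are
$$\{(X,i),\ (X,i+1),\ (Y,i+s(X,Y)),\ (Z,i+s(X,Z))\},\tag{7}$$
one for each vertex $(X,i)$ and each triangle $XYZ$ of $T$ at $X$.

**Lemma 8.** *The natural map $M\to T$ is a trivial circle bundle.*

*Proof.* For a positively oriented triangle $(X,Y,Z)$ put
$$\zeta_{3i}=(X,i),\qquad \zeta_{3i+1}=(Y,i+s(X,Y)),\qquad \zeta_{3i+2}=(Z,i+s(X,Z)).$$
By (5) and (6), the tetrahedra over this triangle are exactly the sets $\{\zeta_l,\zeta_{l+1},\zeta_{l+2},\zeta_{l+3}\}$ with $l\in\mathbb Z_{3p}$. Place $\zeta_l$ at height $l/3$ over the corresponding corner. The tetrahedra then form the standard staircase triangulation of $XYZ\times(\mathbb R/p\mathbb Z)$.

The annulus over an edge $XY$ consists of the triangles $\{(X,i),(X,i+1),(Y,i+s(X,Y))\}$ and those with $X$ and $Y$ exchanged. It does not depend on $Z$. The heights assigned to it from its two sides differ by an affine function of the base point.

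So $M$ is a principal circle bundle over $T$. It is trivial because $T$ is homotopy equivalent to a graph. ∎

The proof also shows that, for an edge $XY$ of $T$,
$$(X,i)\text{ and }(Y,j)\text{ are adjacent}\iff j-i\equiv s(X,Y)\ \text{ or }\ s(X,Y)-1\pmod p.\tag{8}$$

Let $L(X,i)$ be the path with vertices $(Y,i+s(X,Y))$, where $Y$ runs along the link of $X$. The tetrahedra (7) with a fixed $(X,i)$ form the join of the edge $(X,i)(X,i+1)$ with $L(X,i)$. We call this join a *chain*. The $3Np$ chains partition the tetrahedra of $M$.

**Lemma 9.** *(a) Nonconsecutive vertices of a path $L(X,i)$ are not adjacent in $M$.*

*(b) If $(X,i)\ne(X',i')$, then $L(X,i)$ and $L(X',i')$ share at most one vertex.*

*Proof.* Congruences are modulo $p$.

(a) Suppose that the vertices of $L(X,i)$ over $Y$ and $Z$ are adjacent. Then $X,Y,Z$ have three different letters. After exchanging $Y$ and $Z$ if necessary, their cyclic order is $(U,V,W)$.

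By (8), $s(X,Z)-s(X,Y)$ is congruent to $s(Y,Z)$ or to $s(Y,Z)-1$. By (4) and (5), this says that $\varphi(d)\equiv1$ or $\varphi(d)\equiv2$. Injectivity of $\varphi$ gives $d\in\{0,1\}$. So $XYZ$ is a triangle of $T$, and the two vertices are consecutive on the path.

(b) If $X=X'$, the paths are disjoint. Suppose that $X\ne X'$ and that the paths share vertices over $Y\ne Y'$. Then
$$s(X,Y)-s(X',Y)-s(X,Y')+s(X',Y')\equiv0.\tag{9}$$
By (5), this condition is unchanged if we exchange the pairs $\{X,X'\}$ and $\{Y,Y'\}$.

The 4-cycle $XYX'Y'$ of $T$ uses at most three letters, so two opposite vertices have the same letter. We may assume that $X=U_u$ and $X'=U_{u'}$; the other letters are treated in the same way. There are two cases.

* If $Y$ and $Y'$ have the same letter, with indices $y\ne y'$, then the left side of (9) is $\pm4(u-u')(y-y')\not\equiv0$.
* If $\{Y,Y'\}=\{V_v,W_w\}$, then by (4) and (5) the left side is $\pm\big(\varphi(d(u,v,w))-\varphi(d(u',v,w))\big)\not\equiv0$.

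Both cases contradict (9). ∎

### 5.3 From the bundle to a sphere

**Lemma 10.** *There is a simplicial 3-sphere $\Delta$ such that:*

1. *the graph of $M$ is an induced subgraph of the graph of $\Delta$;*
2. *$\Delta$ contains all but $O(N^2)$ tetrahedra of $M$;*
3. *$\Delta$ has $\Theta(N^2)$ other tetrahedra.*

*Proof.* **Step 1: closing the boundary.** For each vertex $X$ of $T$, cone the fibre circle over $X$ from a new vertex. For each boundary edge $XY$, the annulus over $XY$ and the two new discs form a 2-sphere. Cone this sphere from another new vertex.

This adds $12Np$ tetrahedra. It fills each boundary torus of $M$ with a solid torus in which the fibres bound discs. The result is a triangulation $\widehat M$ of
$$(T\times S^1)\cup(\partial T\times D^2)=\partial(T\times D^2).$$

**Step 2: short curves.** We claim that every hexagon of $G$ lifts to a cycle in the dual graph of $M$ of length at most an absolute constant $\lambda$.

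First use $\mathbb Z$ in place of $\mathbb Z_p$ in the definition of $M$. A hexagon crosses six edges of $T$. Choose one triangle of the bundle over each of these edges. Over each of the six triangles of $T$ in the hexagon, connect the two chosen triangles by a path of consecutive staircase tetrahedra. Together these paths form a cycle in the dual graph.

The same cycle can be used for every hexagon and every $N$, for the following reason. The six vertices of $T$ that appear in (3) span the graph of an octahedron. By (4), the sums of $s$ around its eight triangles are $\varphi(2-\epsilon_1-\epsilon_2-\epsilon_3)$ for $\epsilon\in\{0,1\}^3$. These numbers depend neither on the hexagon nor on $N$.

The difference of the shift functions of two hexagons is therefore antisymmetric, by (5), and sums to zero around every triangle of the octahedron. So it has the form $t_Y-t_X$ for some integers $t_X$. The relabelling $(X,i)\mapsto(X,i+t_X)$ then identifies the parts of the bundle over the two hexagons. For large $p$ the cycle remains a cycle modulo $p$, which proves the claim.

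Each such cycle has $p$ translates under $i\mapsto i+1$. A hexagon shares nodes with at most six other hexagons. A cycle over one of those shares a tetrahedron with at most $\lambda^2$ of the translates. So if $p>6\lambda^2$, we can greedily choose one cycle over each hexagon, with no two sharing a tetrahedron.

We realize these cycles as disjoint closed curves through the barycentres of their tetrahedra and of the triangles between them. The curves miss the graph of $M$.

**Step 3: surgery on these curves gives $S^3$.** Draw the honeycomb with one edge direction horizontal, and order its hexagons $H_1,\dots,H_k$ by increasing height. The top edge $\eta_i$ of $H_i$ lies in no earlier hexagon. Let $\gamma_i$ be the curve over $H_i$.

Delete $\eta_k,\dots,\eta_1$ from $G$ in this order. Each edge lies on a cycle when it is deleted, and $G$ has cycle rank $k$. So a spanning tree remains.

The edges of $T$ dual to $\eta_1,\dots,\eta_k$ are arcs with ends on $\partial T$. Move their ends slightly to make them disjoint, and thicken them to thin bands. Removing the bands from $T$ leaves a disc $T_0$. Let $T_i$ be $T_0$ together with the first $i$ bands. Then $\gamma_i$ lies over the interior of $T_i$ and crosses the $i$-th band exactly once.

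Let $E_i$ be the 4-manifold $T_i\times D^2$ with 2-handles attached along $\gamma_1,\dots,\gamma_i$, using any framings. Then $E_0$ is a 4-ball. The manifold $E_i$ arises from $E_{i-1}$ by attaching a 1-handle, namely the $i$-th band times $D^2$, and then a 2-handle along $\gamma_i$. The curve $\gamma_i$ meets the belt sphere of this 1-handle transversally in one point.

By the handle cancellation lemma [RS, Chapter 6], attaching such a pair of handles does not change the PL type. So $E_k$ is a 4-ball, and its boundary is $S^3$. This boundary is obtained from $\widehat M$ by replacing a regular neighbourhood of each $\gamma_i$ with a solid torus in which a chosen longitude of $\gamma_i$ bounds a disc.

**Step 4: triangulating the surgeries.** Stellarly subdivide the tetrahedra met by $\gamma_i$, and then the triangles met by $\gamma_i$. The curve becomes an induced cycle of edges. Now take a derived subdivision near $\gamma_i$, subdividing only simplices that meet it. The simplicial neighbourhood of $\gamma_i$ is then a regular neighbourhood [RS, Chapter 3]. It is a solid torus all of whose vertices are new.

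Replace this solid torus by a triangulated solid torus with the same boundary, in which a longitude bounds a disc. By subdividing the interior of the replacement, we may assume that its boundary is an induced subcomplex. The result is then a simplicial complex.

The operation depends only on how at most $\lambda$ tetrahedra are glued in a cycle. There are finitely many such patterns, so it can be done with $O(1)$ new tetrahedra. It preserves every simplex of $\widehat M$ that misses $\gamma_i$, and it creates no edge between old vertices. The operations for different curves involve disjoint sets of tetrahedra.

Performing all $k=O(N^2)$ operations gives $\Delta$. ∎

### 5.4 Merging the chains

In each chain, the tetrahedra that survive in $\Delta$ split into maximal consecutive *runs*. Each run is the join of an edge with a subpath of some $L(X,i)$. Different runs of the same chain have vertex-disjoint subpaths. There are $3Np$ chains, and each lost tetrahedron creates at most one more run. So there are $O(N^2)$ runs.

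A *block* is a run or a tetrahedron of $\Delta$ not in $M$. The blocks partition the tetrahedra of $\Delta$. Each block is combinatorially a stacked 3-polytope, with all its vertices and edges on its boundary.

Turn each block into a single 3-cell by erasing its interior triangles. This gives a regular CW complex $S'$ homeomorphic to $S^3$, with the same graph as $\Delta$.

We check that $S'$ is strongly regular. By Lemma 9(a) and Lemma 10(1), two vertices of a block are adjacent in $\Delta$ only if they are adjacent in that block. In a tetrahedron, or in the join of an edge with a path, pairwise adjacent vertices span a simplex.

Let $A$ and $B$ be distinct blocks. Suppose they have two nonadjacent common vertices. Then both blocks are runs, and both vertices lie on the subpaths of both runs. This is impossible for two runs of one chain, and it contradicts Lemma 9(b) for runs of different chains.

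So the common vertices of $A$ and $B$, if any, span a simplex of $\Delta$ contained in both. A tetrahedron or an interior triangle of a block belongs to no other block. Hence this simplex lies on the boundary of both blocks and is a cell of $S'$. By Lemma 4(a), $S'$ is strongly regular.

The complex $M$ has $3Np$ vertices, so Lemma 10 gives $f_0(S'),f_3(S')=\Theta(N^2)$. By (8), each edge of $T$ has $2p$ edges of $M$ over it, so
$$f_1(S')\ge3pN(N+1)=\Omega(N^3).$$
Euler's relation and Theorem 2(b) now give $f_1,f_2=\Theta(N^3)$. This proves Theorem 2(a). ∎

## 6. What remains open

I do not claim that the spheres of Theorem 2(a) are shellable. For shellable, dual shellable spheres with $O(n)$ vertices and facets, the maximum number of edges now lies between $\Omega(n^{4/3})$ and $O(n^{3/2})$.

The fatness problem for convex 4-polytopes is not settled here. The large spheres of Theorem 2(a) are not polytopal, by (1). Neither are the spheres of Theorem 1 for $q\ge170$. Indeed, $P(1,b)$ and $P(2,b')$ share a side whenever $b-b'\in\{3,6,\dots,3q/2\}$. A Schlegel diagram would then contain a surface of convex polygons whose adjacency graph contains $K_{5,81}$, and no such surface exists [A+].
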